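# Einstein rigidity of positive quaternion-Kähler manifolds and of all complex Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homma and Semmelmann described the solutions of the linearised Einstein equation on a positive quaternion-Kähler manifold. We treat the full nonlinear equation. Every Wolf space, and every complex Grassmannian of rank at least two, is isolated among all Einstein metrics and satisfies a quantitative rigidity estimate with optimal exponent. The case of $\mathrm{Gr}_k(\mathbb C^N)$ with $N$ even was open. We settle it by computing the third-order obstruction in closed form. Combined with the recent proofs of the LeBrun–Salamon conjecture, this gives rigidity of every positive quaternion-Kähler manifold.

## 1. Introduction

Let $(M^d,g)$ be a compact Einstein manifold with $\mathrm{Ric}=\mu g$ and $\mu>0$. Let $K$ be its space of *infinitesimal Einstein deformations*: the trace-free, divergence-free (tt) tensors $h$ with $\Delta_Lh=2\mu h$. For a metric $\gamma$ with mean scalar curvature $\bar s_\gamma$, put
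$$\mathcal E(\gamma)=\mathrm{Ric}_\gamma-\tfrac1d\,\bar s_\gamma\,\gamma .$$
A tensor $h\in K$ is *integrable to order $i$* if some smooth curve with $\gamma_0=g$ and $\dot\gamma_0=h$ has $\mathcal E(\gamma_t)=O(t^{i+1})$. The metric $g$ is *rigid* if every Einstein metric sufficiently $C^\infty$-close to $g$ is isometric to a multiple of $g$.

### Previous results

Let $M^{4p}$, $p\ge2$, be a positive quaternion-Kähler manifold. Homma and Semmelmann [HS, Theorem A] prove that $K$ is isomorphic to the $2\mu$-eigenspace of the Laplacian on functions. They also describe the destabilising directions, in terms of lower eigenfunctions and one eigenspace of symmetric tensors.

Proofs of the LeBrun–Salamon conjecture, that $M$ is a Wolf space, have since appeared in the preprints [O, HLW, Y]; see also [F]. Together with [K1, GG, SW] they finish the linear theory. There are no destabilising directions, and $K=0$ unless $M=\mathrm{Gr}_2(\mathbb C^{p+2})$. For $\mathrm{Gr}_k(\mathbb C^N)$ with $2\le k\le N-2$ one has $K\cong\mathfrak{su}(N)$ [K1, K2, GG].

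The classification does not decide whether the deformations in Theorem A come from Einstein metrics, because a nearby Einstein metric need not be quaternion-Kähler. The best results on this question are those of Nagy–Semmelmann [NS] for $k=2$, and of Hall [H] and Hall–Schwahn–Semmelmann [HSS] for general $k$. An element of $\mathfrak{su}(N)$ is integrable to order two exactly when its square is scalar. This gives rigidity for odd $N$.

For even $N$ a nonzero cone of deformations survives. Hall [H, §1.1] suggested that these are obstructed at some higher order. To my knowledge rigidity was not known for any even $N$, even for $\mathrm{Gr}_2(\mathbb C^4)$.

### New results

Fix $\alpha\in(0,1)$ and let
$$\Sigma=\{\text{tt-tensors}\}\oplus\{ug:\textstyle\int u=0\}.$$
This is a slice for the action of diffeomorphisms and scalings (see §2).

**Theorem 1.** *Let $(M,g)$ be a Wolf space of dimension at least $8$, or $\mathrm{Gr}_k(\mathbb C^N)$ with $2\le k\le N-2$ and its symmetric metric.*

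*(a) The metric $g$ is rigid.*

*(b) No nonzero infinitesimal Einstein deformation is integrable to order three.*

*(c) There is a constant $C_0$ such that all $h\in\Sigma$ that are small in $C^{2,\alpha}$ satisfy*
$$\|h\|_{C^{2,\alpha}}^{\kappa}\le C_0\|\mathcal E(g+h)\|_{C^{0,\alpha}},\qquad 
\kappa=\begin{cases}3&M=\mathrm{Gr}_k(\mathbb C^N),\ N\text{ even},\\ 2&M=\mathrm{Gr}_k(\mathbb C^N),\ N\text{ odd},\\ 1&\text{otherwise.}\end{cases}$$
*No smaller exponent works.*

The new case is $N$ even. The other cases follow from the earlier work by standard arguments.

**Corollary 2.** *By the classification [O, HLW], Theorem 1 holds for every positive quaternion-Kähler manifold of dimension at least $8$. In particular, no nonzero deformation in [HS, Theorem A] is tangent to a curve of Einstein metrics.*

Only Corollary 2 depends on the classification preprints.

For the Grassmannian we normalise $\mathrm{Ric}=Ng$ and write
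$$l=N-k,\qquad n=kl,\qquad j=n-1,\qquad c=\frac{l-k}{j}.$$
Einstein metrics near $g$ give critical points of a reduced Einstein–Hilbert functional $\Phi$ on $K$, defined in §2. We identify $K$ with the trace-free Hermitian $N\times N$ matrices $X$ by formula (10) below. The main computation is the following.

**Theorem 3.** *One has $\Phi(X)=nN+\nu\operatorname{tr}X^3+\Phi_4(X)+O(|X|^5)$, where $\nu\neq0$ and $\Phi_4$ is a quartic form. If $X^2=1$, then*
$$\Phi_4(X)=\frac{nN(n-1)(k^2-1)(l^2-1)}{4(N^2-1)(N^2-4)(N^2-9)}\,\Big(3+2(n-4)c^2-(4n+1)c^4\Big)>0 .$$

The fact that $\nu\ne0$ is the result of [NS, HSS]; a short proof is included. The use of invariance to identify the cubic term follows [K2, BHMW]. The plan of a second-order obstruction followed by a third-order one parallels the work of Li–Zhang [LZ] on Ricci solitons near complex projective space. The main new tool is an explicit curve of balanced Hermitian metrics, which lets us avoid the third variation of the Ricci tensor.

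## 2. Reduction to finite dimensions

Divide all volume forms by $\mathrm{Vol}(g)$, and set
$$\mathcal S(\gamma)=\tfrac12\int\mathrm{scal}_\gamma\,dv_\gamma,\qquad V(\gamma)=\int dv_\gamma,\qquad \mathcal Y=\mathcal S\,V^{-(d-2)/d}.$$
Integrals with no indicated measure use $dv_g$. Let $G(\gamma)$ be the gradient of $\mathcal Y$ for the fixed $L^2$ product of $g$. It is the image of $\mathcal E(\gamma)$ under an invertible bundle map depending smoothly on $\gamma$. Their $C^{0,\alpha}$ norms are therefore comparable near $g$.

Since $g$ is not a round sphere, the following standard facts hold ([B, 4.57, 4.60]; for this form of Ebin's slice theorem see [GV, §2]).

- Every symmetric 2-tensor is uniquely the sum of a Lie derivative of $g$, a constant multiple of $g$, and an element of $\Sigma$.
- Every metric near $g$ is, up to diffeomorphism and scaling, of the form $g+h$ with $h\in\Sigma$ small in $C^{2,\alpha}$.
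- The Hessian of $\mathcal Y$ is block diagonal on $\Sigma$. Its blocks are nonzero multiples of $\Delta_L-2\mu$ on tt-tensors and of $\Delta-\frac{d}{d-1}\mu$ on functions. The second block is invertible by the Lichnerowicz–Obata theorem.

Let $\pi$ be the $L^2$ projection onto $\Sigma'=\Sigma\cap K^\perp$, and let $h_K$ denote the $K$-component of $h$. By Schauder theory and the inverse function theorem,
$$h\longmapsto (h_K,\ \pi G(g+h))$$
is a local diffeomorphism from $\Sigma^{2,\alpha}$ to $K\times(\Sigma')^{0,\alpha}$. For small $\xi\in K$, define $\zeta(\xi)\in\Sigma'$ by $\pi G(g+\xi+\zeta(\xi))=0$. Then $\zeta(\xi)=O(|\xi|^2)$. Put
$$\Phi(\xi)=\mathcal Y(g+\xi+\zeta(\xi)).$$
This function is smooth and invariant under isometries of $g$. Its gradient is the $K$-component of $G(g+\xi+\zeta(\xi))$. Hence its Taylor expansion has the form $\mathcal Y(g)+\Phi_3+\Phi_4+\cdots$, and for small $h\in\Sigma$,
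$$\|h-h_K-\zeta(h_K)\|_{C^{2,\alpha}}+|\nabla\Phi(h_K)|\le C_1\|G(g+h)\|_{C^{0,\alpha}}.\tag{1}$$

**Lemma 4.** *Let $\gamma_t$ be a smooth curve with $\gamma_0=g$, and suppose $\dot\gamma_0$ is the sum of $h\in K$ and a Lie derivative of $g$.*

*(a) After diffeomorphisms and scalings, $\gamma_t=g+h_t+O(t^5)$ with $h_t=th+O(t^2)\in\Sigma$.*

*(b) $\mathcal Y(\gamma_t)=\mathcal Y(g)+\Phi_3(h)t^3+O(t^4)$.*

*(c) If $G(\gamma_t)=O(t^3)$, then $\mathcal Y(\gamma_t)=\mathcal Y(g)+\Phi_4(h)t^4+O(t^5)$.*

*Proof.* For $i=1,\dots,4$ in turn, remove the components of the $t^i$-coefficient outside $\Sigma$ by a flow for time $t^i$ and a scaling. This gives (a).

Put $\xi_t=(h_t)_K=th+O(t^2)$. Suppose $G(\gamma_t)=O(t^i)$ with $i\in\{2,3\}$. By (1), both $h_t-\xi_t-\zeta(\xi_t)$ and $\nabla\Phi(\xi_t)$ are $O(t^i)$. Since $\pi G$ vanishes at $g+\xi_t+\zeta(\xi_t)$,
$$\mathcal Y(\gamma_t)=\Phi(\xi_t)+O(t^{2i})+O(t^5).$$
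The case $i=2$ always applies and gives (b). If $i=3$, then $\nabla\Phi_3(h)=0$. Hence $\Phi_3(\xi_t)=O(t^5)$, which gives (c). ∎

## 3. The functional on Hermitian metrics

In §§3–6, $M=\mathrm{Gr}_k(\mathbb C^N)$ with $k,l\ge2$. Let $S$ be the tautological bundle and $Q=\mathbb C^N/S\cong S^\perp$. Then $T^{1,0}M=\mathrm{Hom}(S,Q)$ has rank $n$, and $g$ is given by $\langle v,w\rangle=\operatorname{tr}(w^*v)$.

We identify $J$-invariant symmetric tensors with Hermitian forms on $T^{1,0}M$, with Hermitian endomorphisms, and with real $(1,1)$-forms. We normalise the $L^2$ product so that $(\eta,\eta')=\int\operatorname{tr}\eta\eta'$. A function also denotes the corresponding scalar endomorphism, and ${}^\circ$ denotes the trace-free part.

Let $\Box$ be half the Hodge Laplacian. For a unitary frame $(e_i)$, put
$$\operatorname{div}\eta(v)=\sum_i\langle(\nabla_{e_i}\eta)v,e_i\rangle .$$
The complex Hessian $\partial\bar\partial u$ has trace $-\Box u$ and divergence $-\partial\Box u$.

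A Hermitian metric $\gamma=\langle H\cdot,\cdot\rangle$ has Chern connection $\nabla^\gamma=\nabla+H^{-1}\nabla^{1,0}H$. Its torsion, torsion trace and Chern–Ricci form are
$$T(v,w)=H^{-1}\big((\nabla_vH)w-(\nabla_wH)v\big),\qquad \tau(v)=\operatorname{tr}T(v,\cdot),\qquad \rho=Ng-\partial\bar\partial\log\det H .$$
Put $s_C=\operatorname{tr}_\gamma\rho$. Every $(1,0)$ vector field $Z$ satisfies
$$\int\operatorname{tr}(v\mapsto\nabla^\gamma_vZ)\,dv_\gamma=-\int\tau(Z)\,dv_\gamma .$$
The metric is *balanced* if $\tau=0$.

We use the integrated form of Gauduchon's relation between the Riemannian and Chern scalar curvatures ([Ga]; see [LY, §1.2] for this normalisation). With $|T|^2=\sum_{i,i'}|T(e_i,e_{i'})|_\gamma^2$ in a $\gamma$-unitary frame, it reads
$$\mathcal S(\gamma)=\int\big(s_C-\tfrac14|T|^2\big)dv_\gamma=\int\Big(N\operatorname{tr}H^{-1}+\operatorname{Re}\langle\tau,\partial\log\det H\rangle_\gamma-\tfrac14|T|^2\Big)\det H .\tag{2}$$
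The second equality is integration by parts.

Using $\gamma$ and a $\gamma$-unitary frame, regard $\rho$ as an endomorphism and define
$$\mathcal Dw=\sum_i(\nabla^\gamma_{\bar e_i}T)(e_i,w),\qquad \gamma(\mathsf T_1v,v)=\sum_i|T(v,e_i)|^2,\qquad \gamma(\mathsf T_2v,v)=\sum_{i,i'}|\gamma(T(e_i,e_{i'}),v)|^2 .$$

**Lemma 5.** *At a balanced metric $\gamma$, the derivative of $\mathcal S$ in the Hermitian direction $\gamma(\eta\cdot,\cdot)$ is*
$$\operatorname{Re}\int\operatorname{tr}\Big[\eta\Big(\mathcal D-\rho+\tfrac12\mathsf T_1-\tfrac14\mathsf T_2+s_C-\tfrac14|T|^2\Big)\Big]dv_\gamma .$$

*Proof.* Chern divergences integrate to zero because $\tau=0$. The volume form varies by the factor $\operatorname{tr}\eta$. The function $s_C$ varies by $-\operatorname{tr}\eta\rho$ plus a divergence.

The lowered torsion $\gamma(T(v,w),\cdot)$ is linear in $\gamma$. Its variation is
$$\gamma\big((\nabla^\gamma_v\eta)w-(\nabla^\gamma_w\eta)v+\eta T(v,w),\ \cdot\,\big).$$
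Up to a divergence, this contributes $-4\operatorname{Re}\operatorname{tr}\eta\mathcal D+2\operatorname{tr}\eta\mathsf T_2$ to the variation of $|T|^2$. The three inverse metrics in $|T|^2$ contribute $-2\operatorname{tr}\eta\mathsf T_1-\operatorname{tr}\eta\mathsf T_2$. Adding these terms in (2) proves the lemma. ∎

Next take $H=e^{t\eta}$ with $\int\operatorname{tr}\eta=0$. To leading order,
$$\tau=t(\partial\operatorname{tr}\eta-\operatorname{div}\eta),\qquad \tfrac12\int|T|^2=t^2\|\partial\eta\|^2=t^2\big((\Box\eta,\eta)-\|\operatorname{div}\eta\|^2\big).$$
So (2) gives $\mathcal Y=nN+t^2\mathcal Q(\eta)+O(t^3)$, where
$$\mathcal Q(\eta)=\tfrac12((N-\Box)\eta,\eta)+\tfrac12\|\operatorname{div}\eta\|^2-\operatorname{Re}(\operatorname{div}\eta,\partial\operatorname{tr}\eta)+\|\partial\operatorname{tr}\eta\|^2-\tfrac N2\|\operatorname{tr}\eta\|^2.\tag{3}$$
Distinct eigenspaces of $\Box$ are $\mathcal Q$-orthogonal, since $\Box$ commutes with trace and divergence.

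**Lemma 6.** *Let $r$ be Hermitian, with $\Box r=\lambda r$ and $\lambda>N$. Suppose that $\operatorname{tr}r=\theta$ and $\operatorname{div}r=\partial\chi$, where $\chi$ is real and $\Box\chi=\lambda\chi$. Then $\eta\mapsto(r,\eta)+\mathcal Q(\eta)$ has a critical point with critical value*
$$\frac1{2(\lambda-N)}\Big(\|r^\circ\|^2-\frac{\|\theta\|^2}{nj}+\frac{\lambda}{\lambda-N}\|\chi\|^2\Big).$$
*The critical point is a linear combination of $r,\theta,\chi,\partial\bar\partial\theta,\partial\bar\partial\chi$, with coefficients depending only on $n,N,\lambda$.*

*Proof.* Put $u_0=(\theta-\chi)/j$ and $\varphi_0=(u_0-\chi)/\lambda$. Then $r_0=r-u_0-\partial\bar\partial\varphi_0$ is trace-free and divergence-free, and
$$\|r_0\|^2=\|r\|^2-\|\theta-\chi\|^2/j-\|\chi\|^2 .$$
By (3), the operator associated with $\mathcal Q$ preserves the line $\mathbb Rr_0$. The critical value on this line is $\|r_0\|^2/(2(\lambda-N))$, attained at $r_0/(\lambda-N)$.

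The operator also preserves the space of tensors $u+\partial\bar\partial\varphi$, where $u,\varphi$ are real $\lambda$-eigenfunctions. This space is orthogonal to $r_0$, and on it the functional equals
$$(\theta,u)-\lambda(\chi,\varphi)+\tfrac j2\big((2n-1)\lambda-nN\big)\|u\|^2-j\lambda(\lambda-N)(u,\varphi).$$
The quadratic part is nondegenerate. At the critical point $u=-\chi/(j(\lambda-N))$, and the terms containing $\varphi$ cancel. Add the two critical values and use $\|r\|^2=\|r^\circ\|^2+\|\theta\|^2/n$. ∎

## 4. A curve of balanced metrics

Define
$$a=k-c=\frac{l(k^2-1)}j,\qquad b=l+c=\frac{k(l^2-1)}j,\qquad \sigma=j(1-c^2)=\frac{(k^2-1)(l^2-1)}j .$$
These positive numbers satisfy
$$1-ck=\frac al,\qquad 1+cl=\frac bk,\qquad bl-ak=nNc,\qquad ab=\frac{n\sigma}j,\qquad j\sigma=(n+1)^2-N^2 .\tag{4}$$

For $E\in\operatorname{End}S$ and $E'\in\operatorname{End}Q$, write $R_Ev=vE$ and $L_{E'}v=E'v$. A unitary frame of $\mathrm{Hom}(S,Q)$ satisfies
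$$\sum_i e_iEe_i^*=\operatorname{tr}E,\qquad \sum_i e_i^*E'e_i=\operatorname{tr}E'.\tag{5}$$

Let $X$ be a trace-free Hermitian matrix. Along $S\oplus Q$ write $X=\begin{pmatrix}A&C\\B&D\end{pmatrix}$, so that $C=B^*$. In the graph chart centred at a point, the frames $\binom1Z$ of $S$ and $\binom{-Z^*}1$ of $S^\perp$ are unitary and parallel to first order. Hence, for $v\in T^{1,0}M$,
$$\nabla_vA=Cv,\qquad\nabla_vD=-vC,\qquad\nabla_vB=Dv-vA,\qquad\nabla_vC=0.\tag{6}$$
The derivatives along $\bar v$ follow by taking adjoints. Put
$$f=\operatorname{tr}A=-\operatorname{tr}D,\qquad q=\operatorname{tr}CB,\qquad \Pi v=\operatorname{tr}(Cv)\,B .$$
By (6), the full Hessian of $f$ is $\partial\bar\partial f=L_D-R_A$, and $\Box f=Nf$.

Let $U$ be the $S$-block of $e^{tX}$, and let $W$ be the inverse of the $Q$-block of $e^{-tX}$. These are the metrics induced on $S$ and on the quotient $Q$ by the inner product $e^{tX}$. Set
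$$\psi=\log\det U,\qquad g_t(v,w)=e^{c\psi}\operatorname{tr}(w^*vU^{-1}).$$
Thus $H=e^{c\psi}R_{U^{-1}}$ and $\det H=e^{(cn-l)\psi}=e^{-a\psi}$.

**Proposition 7.** *The metrics $g_t$ are balanced, and $|T|^2=2\sigma|\partial\psi|^2_{g_t}$. The Hermitian part of $G(g_t)$ is $t^2r+O(t^3)$, where $\int\operatorname{tr}r=0$ and*
$$2r=kR_{CB}+lL_{BC}-(n-\sigma)\Pi-(1+\sigma)q-\beta\tag{7}$$
*for a real function $\beta$. If $X^2=1$, then*
$$\beta=(k^2+l^2-2)q+jNc^2f^2+\mathrm{const}.$$

*Proof.* Write $\partial\psi(v)=\operatorname{tr}(\Gamma v)$ with $\Gamma\in\mathrm{Hom}(Q,S)$. Formula (6), applied to $e^{tX}$, gives $U^{-1}\nabla_vU=\Gamma v$ and $\Gamma=tC+O(t^2)$. Therefore
$$T(v,w)=v\Gamma w-w\Gamma v+c\operatorname{tr}(\Gamma v)w-c\operatorname{tr}(\Gamma w)v.\tag{8}$$
Taking the trace gives $\tau=(k-l+cj)\partial\psi=0$.

Until we expand in $t$, norms and adjoints refer to the metrics $U$ on $S$ and $e^{c\psi}$ on $Q$. These induce $g_t$. Squaring (8) and using (5) gives
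$$\begin{aligned}g_t(\mathsf T_1v,v)&=(k-2c)|v\Gamma|^2+(l+2c)|\Gamma v|^2+c^2|\Gamma|^2|v|^2-(2+nc^2)|\operatorname{tr}\Gamma v|^2,\\ g_t(\mathsf T_2v,v)&=2(1+c^2)\big(|\Gamma|^2|v|^2-|\operatorname{tr}\Gamma v|^2\big)+4c\big(|\Gamma v|^2-|v\Gamma|^2\big).\end{aligned}$$
The trace of either formula gives $|T|^2=2\sigma|\Gamma|^2$. Since $1+jc^2=n-\sigma$, we also obtain
$$g_t\big((\mathsf T_1-\tfrac12\mathsf T_2)v,v\big)=k|v\Gamma|^2+l|\Gamma v|^2-(n-\sigma)|\operatorname{tr}\Gamma v|^2-|\Gamma|^2|v|^2.\tag{9}$$

The metric $g+\partial\bar\partial\psi$ is the symmetric metric associated with the inner product $e^{tX}$. It is therefore induced by $U$ and $W$. As endomorphisms with respect to $g_t$, it follows that
$$\partial\bar\partial\psi=\Xi:=e^{-c\psi}(L_W-R_U),\qquad \rho=e^{-c\psi}(aL_W+bR_U).$$

By (8), $T$ is the image of $\partial\psi$ under a holomorphic bundle map. So $\nabla^{g_t}_{\bar e_i}T$ is given by (8) with $(\Xi e_i)^*$ in place of $\Gamma$. Summing with (5) and using (4),
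$$\begin{aligned}e^{c\psi}\mathcal D&=kL_W+lR_U-\operatorname{tr}U-\operatorname{tr}W+c(k\operatorname{tr}W-l\operatorname{tr}U)-c(L_W-R_U)\\&=aL_{W^\circ}+bR_{U^\circ}.\end{aligned}$$
Thus $\mathcal D-\rho=-s_C/n$. By Lemma 5, the Hermitian gradient of $\mathcal Y$ with respect to $g_t$ is
$$V^{-j/n}\Big(\tfrac12\mathsf T_1-\tfrac14\mathsf T_2-\tfrac14|T|^2+\tfrac jn(s_C-\mathcal S/V)\Big).$$

Now $s_C=e^{-c\psi}(ak\operatorname{tr}W+bl\operatorname{tr}U)=nN+O(t^2)$, because $bl-ak=nNc$. Hence this gradient is $O(t^2)$, and its leading term is unchanged on passing to the $L^2$ product of $g$. Formula (9) gives (7), and scale invariance gives $\int\operatorname{tr}r=0$.

If $X^2=1$, then modulo $t^3$,
$$\operatorname{tr}U=k+tf+\tfrac k2t^2,\qquad \operatorname{tr}W=l-tf+(\tfrac l2-q)t^2,\qquad\psi=tf+\tfrac12qt^2 .$$
Hence $s_C=nN+\frac12t^2\big(nN(1-c^2f^2)-(ak+bl)q\big)+O(t^3)$. Since $ak+bl=\frac nj(k^2+l^2-2)$, this gives the formula for $\beta$. ∎

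The next lemma shows that the restriction to Hermitian metrics loses nothing to the order we need.

**Lemma 8.** *Let $\eta(X)$ be a Hermitian tensor field that is a homogeneous quadratic, $\mathrm U(N)$-equivariant function of $X$. Then $G(g_t+t^2\eta(X))=t^2G_2+O(t^3)$ with $G_2$ divergence-free. If the Hermitian part of $G_2$ vanishes for some $X$, then $G_2=0$ for that $X$.*

*Proof.* The metric depends only on $tX$. So the $t^i$-coefficient $G_i$ is an equivariant homogeneous polynomial of degree $i$ in $X$. At a point, its $(2,0)$-part $G_i(v,v)$ is a $\mathrm U(k)\times\mathrm U(l)$-invariant polynomial, of degree $i$ in $(A,B,C,D)$ and degree two in $v$.

A unit scalar acting on $Q$ has weight $1$ on $v$ and $B$, weight $-1$ on $C$, and weight $0$ on $A$ and $D$. Therefore $G_1^{2,0}=0$, and $G_2^{2,0}$ is quadratic in $C$. With Proposition 7 this gives $G_1=0$. Diffeomorphism invariance of $\mathcal Y$ then shows that $G_2$ is divergence-free.

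The representation $\mathrm{Sym}^2(S^*\otimes Q)$ has exactly two irreducible summands, and they are inequivalent. So $G_2(v,v)$ is a linear combination of
$$2(\operatorname{tr}Cv)^2=\nabla^2_{v,v}f^2\qquad\text{and}\qquad 2\operatorname{tr}(CvCv)=\nabla^2_{v,v}\operatorname{tr}A^2 .$$
The coefficients are constant by equivariance. Thus $G_2^{2,0}=(\nabla^2u)^{2,0}$ for a complex function $u$. If the Hermitian part of $G_2$ vanishes, then $G_2^{2,0}$ is itself divergence-free. Integration by parts gives $\|G_2^{2,0}\|^2=(G_2^{2,0},\nabla^2u)=0$. ∎

### The kernel and the cubic term

We have
$$\dot g_0=cf-R_A=h_X+\tfrac aN\nabla^2f,\qquad h_X:=-\tfrac1N\big(aL_{D^\circ}+bR_{A^\circ}\big).\tag{10}$$
By (5) and (6), $\operatorname{div}(bR_{A^\circ})=\sigma\,\partial f=-\operatorname{div}(aL_{D^\circ})$. So $h_X$ is a tt-tensor. Lemma 8 with $\eta=0$ gives $G(g_t)=O(t^2)$, whence $h_X\in K$.

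The map $X\mapsto h_X$ is nonzero and equivariant. Since $K\cong\mathfrak{su}(N)$, it is an isomorphism onto $K$. These are the deformations constructed in [GG, H].

Differentiate Lemma 4(b) along $g_t$. Since $G_2$ is orthogonal to $\nabla^2f$, formula (7) gives
$$3\Phi_3(X)=(r,h_X)=-\frac\sigma{2N}\int\big(a\operatorname{tr}(D^\circ BC)+b\operatorname{tr}(A^\circ CB)\big).$$
Take $X=ee^*-1/N$ for a unit vector $e$, and let $s$ be the squared length of its projection to $S$. The two traces are then $(1-\frac1l)s(1-s)^2$ and $(1-\frac1k)s^2(1-s)$. So $\Phi_3(X)<0$. Every invariant cubic form is a multiple of $\operatorname{tr}X^3$, and hence $\Phi_3=\nu\operatorname{tr}X^3$ with $\nu\neq0$.

## 5. The functional along the curve

In §§5–6 assume $X^2=1$. Then $N\ge4$ is even, and
$$CB=1-A^2,\qquad BC=1-D^2,\qquad DB=-BA.$$
Put
$$q_1=\operatorname{tr}(ACB),\qquad q_2=\operatorname{tr}(CBCB),\qquad m=\frac n{N^2-1},\qquad z=\frac{n-2}{N^2-9}.$$
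Formulas (5) and (6) give
$$\Box f^2=2Nf^2-2q,\qquad \Box q=2Nq-2f^2-2n,\qquad|\partial q|^2=4(q-q_2).$$
So for $\varepsilon=\pm1$,
$$F_\varepsilon:=\tfrac12(q-\varepsilon f^2)-\frac n{2(N+\varepsilon)}\quad\text{satisfies}\quad\Box F_\varepsilon=\lambda_\varepsilon F_\varepsilon,\qquad\lambda_\varepsilon=2(N+\varepsilon).\tag{11}$$

**Lemma 9.** *One has $\int f^2=m$, $\int q=Nm$, and*
$$\int f^4=3mz,\quad\int f^2q=Nmz,\quad\int q^2=m(n+3z),\quad\int fq_1=m(1-3z),\quad\int q_2=Nm(1-z).$$

*Proof.* The first two formulas follow from $\int F_\pm=0$.

Since $\Box f=Nf$, every function $u$ satisfies $N\int fu=\int\nabla_Bu$. Also $\nabla_BA=1-A^2$. Taking $u=f^3$, $q_1$ and $fq$ gives
$$N\!\int f^4=3\!\int f^2q,\qquad N\!\int fq_1=\int(3q_2-2q),\qquad N\!\int f^2q=\int(q^2-2fq_1).$$
Let $I=\int f^4$. From $\int F_+F_-=0$ we get $\int q^2=I+nm$. From $\int q\Box q=\int|\partial q|^2$ and the first relation we get $\int q_2=N(m-I/3)$. The second relation now gives $\int fq_1=m-I$. The third gives $(N^2-9)I=3(n-2)m$. ∎

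**Proposition 10.** *One has $\mathcal Y(g_t)=nN+Y_0t^4+O(t^5)$, where*
$$Y_0=\frac{m\sigma N}{8j^2}\Big(1-3n+\frac{n^3(n+2)}{N^2-1}-\frac{(n-2)(n+4)(n^2-3n+1)}{N^2-9}\Big).\tag{12}$$

*Proof.* Here $U=\cosh t+A\sinh t$, so
$$\psi=tf+\tfrac12t^2q-\tfrac13t^3q_1+t^4\big(\tfrac16q-\tfrac14q_2\big)+O(t^5).$$
The function $I_s(t)=\int e^{-s\psi}$ is even in $t$, because $-X$ is unitarily conjugate to $X$. Its $t^4$-coefficient is
$$\int\Big(\tfrac{s^4}{24}f^4-\tfrac{s^3}4f^2q+s^2\big(\tfrac18q^2-\tfrac13fq_1\big)-s\big(\tfrac16q-\tfrac14q_2\big)\Big).$$
Writing $\hat s=s(N-s)$, Lemma 9 yields
$$I_s=1-\tfrac12m\hat s\,t^2+\tfrac1{24}m\hat s\big(3z(\hat s-2)+2\big)t^4+O(t^6).\tag{13}$$

From $\Gamma=\sinh t\;U^{-1}C$ we get
$$\partial_t\psi=f+\nabla_B\psi,\qquad|\partial\psi|_{g_t}^2=e^{-c\psi}\sinh t\;\nabla_B\psi .$$
Also $s\int e^{-s\psi}\nabla_B\psi=-N\int fe^{-s\psi}$, so $I_s'=(N-s)\int fe^{-s\psi}$. Insert these formulas in (2). Since $\operatorname{tr}H^{-1}=le^{-c\psi}\operatorname{tr}U$ and $a+c=k$, we find
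$$\frac{\mathcal S(g_t)}{nN}=\cosh t\;I_k+\frac1n\Big(1+\frac\sigma{2n}\Big)\sinh t\;I_k',\qquad V(g_t)=I_a .$$

We have $\hat k=n$ and $\hat a=n\sigma/j$. By (4),
$$\frac1m=n+2-\frac{j\sigma}n,\qquad z(n+4)-1=\frac{j\sigma}{N^2-9}.$$
By (13), the coefficients $S_i$ of $\mathcal S/(nN)$ and $V_i$ of $V$ are therefore
$$S_2=-\frac{m\sigma}2=\frac jnV_2,\qquad S_4=\frac{m\sigma}{24}\Big(\frac3n-1+3zj+\frac{6z(n-2)}n\Big),\qquad\frac jnV_4=\frac{m\sigma}{24}\Big(\frac{3zn\sigma}j-6z+2\Big).$$
The $t^2$-term of $\mathcal Y=\mathcal SV^{-j/n}$ vanishes, and
$$Y_0=nN\Big(S_4-\frac jnV_4+\frac j{2n^2}V_2^2\Big)=\frac{m\sigma^2N}{8j}\Big(\frac{n^2}{N^2-1}-\frac{n^2-3n+1}{N^2-9}\Big).$$
Replacing one factor $\sigma$ by $((n+1)^2-N^2)/j$ gives (12). ∎

## 6. The second-order correction

We now split $r$ into eigentensors of $\Box$ and apply Lemma 6. For $\varepsilon=\pm1$ write
$$x=\varepsilon N,\qquad y=x+2,\qquad P=n+1+x,\qquad P'=n+1-x .$$
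Then $PP'=j\sigma$, $\lambda_\varepsilon=2\varepsilon(y-1)$ and $\lambda_\varepsilon-N=\varepsilon y$.

Up to constants, $q=\sum_\varepsilon F_\varepsilon$ and $f^2=-\sum_\varepsilon\varepsilon F_\varepsilon$. By Lemma 9,
$$\|F_\varepsilon\|^2=(F_\varepsilon,q)=\frac m2\Big(\frac n{x+1}-\frac{n-2}{x+3}\Big)=\frac{mP}{y^2-1}\neq0.\tag{14}$$

### Eigentensors

Let $\Pi_\varepsilon$ be $\frac12(\Pi+\varepsilon L_DR_A)$ minus the constant that makes its trace equal to $F_\varepsilon$. We claim that $\Box\Pi_\varepsilon=\lambda_\varepsilon\Pi_\varepsilon$.

The field $\Pi$ depends linearly and equivariantly on $X\otimes X\in\operatorname{End}(\mathbb C^N\otimes\mathbb C^N)$. Composing $X\otimes X$ with the flip of the two factors replaces $\Pi$ by $L_DR_A$. So $\frac12(\Pi\pm L_DR_A)$ are the images of the restrictions of $X\otimes X$ to $\mathrm{Sym}^2\mathbb C^N$ and $\Lambda^2\mathbb C^N$.

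Each of $\operatorname{End}(\mathrm{Sym}^2\mathbb C^N)$ and $\operatorname{End}(\Lambda^2\mathbb C^N)$ is the sum of the trivial representation, the adjoint representation, and one further irreducible representation. The adjoint components of our two elements vanish, because their partial traces $\frac12(X\operatorname{tr}X\pm X^2)$ are scalar. Thus $\Pi_\varepsilon$ lies in a single isotypic component.

On a compact symmetric space the Hodge Laplacian is the Casimir operator [IT]. Hence $\Pi_\varepsilon$ is an eigentensor. Taking its trace and using (11) and (14) proves the claim.

The bundle of trace-free endomorphisms of $S^*\otimes Q$ splits into parallel summands
$$\operatorname{End}^\circ S\ \oplus\ \operatorname{End}^\circ Q\ \oplus\ (\operatorname{End}^\circ S\otimes\operatorname{End}^\circ Q).$$
The projections commute with $\Box$. Correspondingly,
$$\Pi^\circ=\Pi^S+\Pi^Q+\Pi^{SQ},\qquad \Pi^S=\tfrac1lR_{(CB)^\circ},\qquad\Pi^Q=\tfrac1kL_{(BC)^\circ}.$$
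By (7) and $\int\operatorname{tr}r=0$, we get $r=r_++r_-$, where
$$\Box r_\varepsilon=\lambda_\varepsilon r_\varepsilon,\qquad 2r_\varepsilon^\circ=\sigma\Pi^\circ_\varepsilon-n\Pi_\varepsilon^{SQ}.$$

### The trace-free part

By orthogonality of eigenspaces, the squared norm of each component of $\Pi^\circ_\varepsilon$ equals its inner product with $\Pi$. Lemma 9 gives
$$\|\Pi_\varepsilon^\circ\|^2=\frac12\int\Big(q^2-\varepsilon(q-q_2)-\frac{q(q-\varepsilon f^2)}n\Big)=\frac{mj(ny+2)}{2n(y+1)},$$
$$\|\Pi^S_\varepsilon\|^2=\frac1{2l}\int\Big(q_2-\varepsilon fq_1-\frac{q(q-\varepsilon f^2)}k\Big)=\frac{m(k^2-1)(\varepsilon k+2)}{2n(y+1)} .$$
The formula for $\Pi^Q_\varepsilon$ is the second one with $k$ and $l$ interchanged. Since
$$(k^2-1)(\varepsilon k+2)+(l^2-1)(\varepsilon l+2)=j(ny+2)-PP'y,$$
subtraction gives $\|\Pi^{SQ}_\varepsilon\|^2=mj\sigma y/(2n(y+1))$. Therefore
$$\|r^\circ_\varepsilon\|^2=\tfrac14\Big(\sigma^2\|\Pi_\varepsilon^\circ\|^2+n(n-2\sigma)\|\Pi^{SQ}_\varepsilon\|^2\Big)=\frac{m\sigma\big(n^2jy+(2-ny)PP'\big)}{8n(y+1)}.\tag{15}$$

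### Trace and divergence

By (5) and (6),
$$2\operatorname{div}R_{CB}=\partial(kq-f^2),\qquad2\operatorname{div}L_{BC}=\partial(lq-f^2),\qquad2\operatorname{div}\Pi=-N\partial (f^2) .$$
So (7) gives
$$2\operatorname{tr}r=-j\sigma q-n\beta,\qquad 4\operatorname{div}r=-\partial(2\sigma q+\beta).$$
We have $k^2+l^2=x^2-2n$ and $j^2c^2=x^2-4n$. Hence the $\lambda_\varepsilon$-component of $\beta$ is
$$\Big(x^2-2n-2-\frac{x(x^2-4n)}j\Big)F_\varepsilon=\frac{P'}j(y^2-2P)F_\varepsilon .$$
Thus $\operatorname{tr}r_\varepsilon=\theta_\varepsilon$ and $\operatorname{div}r_\varepsilon=\partial\chi_\varepsilon$, where
$$\theta_\varepsilon=-\frac{P'}{2j}\big(ny^2-(n+1)P\big)F_\varepsilon,\qquad\chi_\varepsilon=-\frac{P'y^2}{4j}F_\varepsilon.\tag{16}$$

### Proof of Theorem 3

The cubic term was found in §4. Let $\eta_\varepsilon$ be the critical point that Lemma 6 assigns to $r_\varepsilon$, and let $Y_\varepsilon$ be its critical value. Put
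$$\eta=\eta_++\eta_-,\qquad \gamma_t=g_t+t^2\eta .$$
By criticality, the Hermitian part of $G(\gamma_t)$ is $O(t^3)$.

The explicit formula for $\eta$ extends to a homogeneous quadratic equivariant function of all trace-free Hermitian $X$: multiply its constant terms by $\operatorname{tr}X^2/N$. Lemma 8 therefore gives
$$G(\gamma_t)=O(t^3).\tag{17}$$
Taylor's formula gives $\mathcal Y(\gamma_t)=\mathcal Y(g_t)+t^4\big((r,\eta)+\mathcal Q(\eta)\big)+O(t^5)$. By Lemma 4(c),
$$\Phi_4(X)=Y_0+Y_++Y_- .$$

Insert (14)–(16) in Lemma 6. The result is $Y_\varepsilon=\dfrac{\varepsilon m\sigma}{16j^2}\,\mathcal R(2+\varepsilon N)$, where
$$\mathcal R(y)=\frac{j^2\big(n^2jy+(2-ny)PP'\big)}{ny(y+1)}-\frac{2P'\big(ny^2-(n+1)P\big)^2}{ny(y^2-1)}+\frac{jP'y^2}{y+1},$$
with $P=y+n-1$ and $P'=n+3-y$. The three residues and the expansion at infinity give
$$\mathcal R(y)=(n+1)y^2-(9n+7)y+c_0-\frac{n^3(n+2)}{y-1}+\frac{2j^2(n+3)^2}y-\frac{n^4+5n^3-31n^2+2n+68}{y+1},$$
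where $c_0$ is independent of $y$. Hence
$$Y_++Y_-=\frac{m\sigma N}{8j^2}\Big(-5n-3-\frac{n^3(n+2)}{N^2-1}+\frac{2j^2(n+3)^2}{N^2-4}-\frac{n^4+5n^3-31n^2+2n+68}{N^2-9}\Big).$$
Adding (12),
$$\Phi_4(X)=\frac{m\sigma N}{4j^2}\Big(-4n-1+\frac{j^2(n+3)^2}{N^2-4}-\frac{n^4+2n^3-22n^2+14n+30}{N^2-9}\Big).$$
Over the denominator $(N^2-4)(N^2-9)$, the bracket has numerator
$$-(4n+1)N^4+(2n^3+20n^2+26n-8)N^2-(5n^4+28n^3+70n^2-20n-3).$$
Substituting $N^2=4n+j^2c^2$ turns this into $j^4\big(3+2(n-4)c^2-(4n+1)c^4\big)$. This proves the stated formula.

Finally, $k,l\ge2$ implies $2|l-k|<kl-1$, so $c^2<\frac14$. Therefore
$$3+2(n-4)c^2-(4n+1)c^4=(3-8c^2-c^4)+2nc^2(1-2c^2)>0 .\qquad∎$$

For example, on $\mathrm{Gr}_2(\mathbb C^4)$ one finds $Y_0=\frac{74}{525}$, $Y_+=-\frac3{175}$ and $Y_-=\frac2{15}$. Their sum is $\Phi_4(X)=\frac9{35}$.

## 7. Proof of Theorem 1

We first show that on a Grassmannian there is $c_1>0$ with
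$$|\nabla\Phi(X)|\ge c_1|X|^\kappa\qquad\text{for small }X.\tag{18}$$
Use the trace inner product on matrices. By Theorem 3,
$$\nabla\Phi(X)=3\nu(X^2)^\circ+\nabla\Phi_4(X)+O(|X|^4).$$
If $N$ is odd, no nonzero trace-free Hermitian matrix has scalar square. So (18) holds with $\kappa=2$.

Let $N$ be even, and suppose (18) fails. Then there is a sequence of nonzero matrices $X\to0$ along which $\nabla\Phi(X)=o(t^3)$, where $t=(\operatorname{tr}X^2/N)^{1/2}$. It follows that $X^2=t^2+O(t^3)$. So every eigenvalue of $X$ is $\pm t+O(t^2)$.

Let $E=\operatorname{sign}X$. Then $E^2=1$ and $X=tE+Z$, where $Z=O(t^2)$ commutes with $E$. The integer $\operatorname{tr}E$ is $O(t)$, so eventually $\operatorname{tr}E=0$ and $\operatorname{tr}Z=0$. Consequently
$$\operatorname{tr}(X^2E)=t^2\operatorname{tr}E+2t\operatorname{tr}Z+\operatorname{tr}(Z^2E)=O(t^4).$$
Euler's identity for $\Phi_4$ now gives
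$$\langle\nabla\Phi(X),E\rangle=4\Phi_4(E)\,t^3+O(t^4).$$
By Theorem 3, $\Phi_4(E)$ is a fixed positive number. This contradicts $\nabla\Phi(X)=o(t^3)$ and proves (18).

For the other Wolf spaces $K=0$, so (18) holds trivially. In all cases, (1) and (18) give, for small $h\in\Sigma$,
$$\|h\|_{C^{2,\alpha}}\le C_2\big(|h_K|+\|G(g+h)\|_{C^{0,\alpha}}\big)\le C_3\|\mathcal E(g+h)\|_{C^{0,\alpha}}^{1/\kappa}.$$
This is the estimate in (c). Together with the slice theorem it gives (a).

Suppose that $0\neq h\in K$ were integrable to order three. Lemma 4(a) would give $h_t=th+O(t^2)\in\Sigma$ with $\mathcal E(g+h_t)=O(t^4)$. This contradicts the estimate, since $\kappa\le3$. So (b) holds.

For optimality it suffices to find a curve $h_t\in\Sigma$ with $h_0=0$, $\dot h_0\ne0$ and $\mathcal E(g+h_t)=O(t^\kappa)$. For $\kappa=1$ take any line in $\Sigma$. For $\kappa=2$ take a line in $K$. For $\kappa=3$ apply Lemma 4(a) to the curve in (17). ∎

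## References

[B] A. Besse, *Einstein Manifolds*, Springer, 1987.

[BHMW] W. Batat, S. J. Hall, T. Murphy, J. Waldron, *Rigidity of $SU_n$-type symmetric spaces*, Int. Math. Res. Not. (2024).

[F] B. Fu, *The classification of Fano contact manifolds revisited*, arXiv:2611.01423.

[Ga] P. Gauduchon, *La 1-forme de torsion d'une variété hermitienne compacte*, Math. Ann. 267 (1984).

[GG] J. Gasqui, H. Goldschmidt, *Radon Transforms and the Rigidity of the Grassmannians*, Ann. of Math. Studies 156, 2004.

[GV] M. Gursky, J. Viaclovsky, *Rigidity and stability of Einstein metrics for quadratic curvature functionals*, J. reine angew. Math. 700 (2015).

[H] S. J. Hall, *The Fubini–Study metric on an 'odd' Grassmannian is rigid*, arXiv:2403.18757.

[HLW] Z. Hu, K. Liu, X. Wan, *Transverse rational curves and the LeBrun–Salamon conjecture*, arXiv:2610.10410.

[HS] Y. Homma, U. Semmelmann, *Eigenvalue estimates and stability of positive quaternion-Kähler manifolds*, arXiv:2604.01333.

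[HSS] S. J. Hall, P. Schwahn, U. Semmelmann, *On the rigidity of the complex Grassmannians*, Trans. Amer. Math. Soc. (2025).

[IT] A. Ikeda, Y. Taniguchi, *Spectra and eigenforms of the Laplacian on $S^n$ and $P^n(\mathbb C)$*, Osaka J. Math. 15 (1978).

[K1] N. Koiso, *Rigidity and stability of Einstein metrics – the case of compact symmetric spaces*, Osaka J. Math. 17 (1980).

[K2] N. Koiso, *Rigidity and infinitesimal deformability of Einstein metrics*, Osaka J. Math. 19 (1982).

[LY] K. Liu, X. Yang, *Ricci curvatures on Hermitian manifolds*, Trans. Amer. Math. Soc. 369 (2017); arXiv:1404.2481.

[LZ] Y. Li, W. Zhang, *Rigidity of complex projective spaces in Ricci shrinkers*, Calc. Var. Partial Differential Equations 62 (2023).

[NS] P.-A. Nagy, U. Semmelmann, *Second order Einstein deformations*, arXiv:2305.07391.

[O] OpenAI, *Contact Fano manifolds and the LeBrun–Salamon conjecture*, preprint, 23 September 2026, github.com/openai/math.

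[SW] U. Semmelmann, G. Weingart, *Stability of compact symmetric spaces*, J. Geom. Anal. 32 (2022).

[Y] Y.-G. Ye, *The singular LeBrun transform: complex conformal and contact geometry*, arXiv:2611.21010.
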